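\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\Rz}{\mathbb{R}}
\newcommand{\Nz}{\mathbb{N}}
\newcommand{\Ez}{\mathbb{E}}
\newcommand{\epsi}{\varepsilon}
\newcommand{\e}{\mathrm{e}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\lz}{\langle z\rangle}
\newcommand{\layer}{\delta_{\{t=0\}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\begin{document}

\title[Nonconvergence in the De Giorgi conjecture]{Nonconvergence of
De Giorgi's elliptic regularization for finite-energy data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Semilinear wave equation, Elliptic regularization, Nonuniqueness}
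\subjclass{35L71}

\begin{abstract}
For $d\ge3$ and $p>6$ we construct compactly supported finite-energy data for
which De Giorgi's elliptic regularization of the semilinear wave equation has
no limit, whether the time horizon is finite or infinite. For $d=3$ the
threshold $6$ is optimal, and the construction shows that energy-conserving
solutions of the defocusing supercritical equation are not unique.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the following conjecture of {\sc De Giorgi} \cite{DG}.

\begin{conjecture}\label{conj}
Let $p\ge4$ be an even integer, $T=\infty$, and $u^0,u^1\in C_0^\infty(\Rz^d)$.
Denote by $u^\epsi$ the minimizer of
$$I_\epsi(u):=\int_{\Rz^d\times(0,T)}\e^{-t/\epsi}\left(|u_{tt}|^2
+\epsi^{-2}|\nabla u|^2+\epsi^{-2}|u|^p\right)dx\,dt$$
subject to $u(0)=u^0$ and $u_t(0)=u^1$. Then $u^\epsi$ has a limit $u$ as
$\epsi\to0$, and
\begin{equation}\label{PDE}
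\Box u+f(u)=0,\qquad \Box:=\partial_{tt}-\Delta,\quad f(r):=\frac p2|r|^{p-2}r.
\end{equation}
\end{conjecture}

Convergence \emph{along subsequences} was proved by {\sc Stefanelli} \cite{St}
for $T<\infty$ and by {\sc Serra \& Tilli} \cite{ST} for $T=\infty$. Both
results hold for all real $p>2$ and all data in $H^1\cap L^p$. We shall use the
second one in the following form, where
$E(a,b):=\frac12\int(|b|^2+|\nabla a|^2+|a|^p)\,dx$.

\begin{theorem}[Serra \& Tilli]\label{ST}
Let $T=\infty$, $p>2$, and $u^0,u^1\in H^1\cap L^p$. Then
$\|u^\epsi_t(t)\|_{L^2}$ is bounded uniformly in $t\ge0$ and $\epsi\in(0,1)$.
Every sequence $\epsi\to0$ has a subsequence along which $u^\epsi$ converges,
a.e.\ and in $L^q_{\rm loc}(\Rz^d\times[0,\infty))$ for all $q\in[2,p)$, to a
distributional solution $u$ of \eqref{PDE} with data $(u^0,u^1)$. Moreover,
$E(u(t),u_t(t))\le E(u^0,u^1)$ for a.e.\ $t$.
\end{theorem}

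We call any such $u$ a \emph{De Giorgi limit}. The question left open by these
theorems is whether the extraction of subsequences can be avoided for large
$p$, see \cite{Te,MP}. A positive answer would make the minimization of
$I_\epsi$ a selection principle for \eqref{PDE}, as discussed in
\cite{Survey}. Our main result is that the answer is negative.

\begin{theorem}\label{main}
Let $d\ge3$, $p>6$, and $k\in\Nz$. There exist compactly supported data
$u^0\in H^1\cap L^p$ and $u^1\in C^k$ with the following property. For every
$T\in(0,\infty]$ and every $r\in(0,T)$, the minimizers $u^\epsi$ have
uncountably many limit points as $\epsi\to0$ in the sense of distributions on
$\{t>0,\ |x|+t<r\}$. In particular, $\lim_{\epsi\to0}u^\epsi$ exists there
neither in distributions nor almost everywhere. If $p\ge1000$, then $u^0$ is
continuous.
\end{theorem}

For $d=3$ and $2<p<6$, finite-energy weak solutions are unique \cite{GV}, so
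the whole family converges. The threshold $6$ is therefore optimal in three
dimensions. The construction also answers the uniqueness question for
\eqref{PDE} itself, throughout the three-dimensional supercritical range.

\begin{theorem}\label{nonuniq}
Let $d=3$ and $p>6$. There is a compactly supported $u^0\in H^1\cap L^p$ such
that \eqref{PDE} has uncountably many solutions
$$u\in C([0,2];H^1\cap L^p)\cap C^1([0,2];L^2)$$
with data $(u^0,0)$. All of them conserve the energy and are bounded on
$\Rz^3\times[t_0,2]$ for every $t_0>0$.
\end{theorem}

Note that our $u^0$ is not smooth. Theorem \ref{main} disproves full
convergence in the class of data treated in \cite{St,ST}, but it does not
decide Conjecture \ref{conj} for $C_0^\infty$ data. We return to this in
Subsection \ref{comments}.

The proof rests on an odd approximate solution of \eqref{PDE} which multiplies
the mean of an incoming perturbation by an arbitrarily large factor (Section
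\ref{ampl}). We place copies of it at a sequence of scales tending to zero. An
arbitrarily small even change of $u^1$ then steers the solution at a fixed
scale (Section \ref{cascade}). The minimizers have to follow, because they
propagate information at finite speed in the limit (Section \ref{locality}) and
so preserve the oddness near the origin. Baire's theorem concludes the argument
in Section \ref{proofs}.

De Giorgi's method has been extended to abstract, forced, and doubly nonlinear
equations in \cite{ST2,TT,MP,ABMS}, again up to subsequences. As for
\eqref{PDE} with supercritical $p$, {\sc Struwe} \cite{Struwe} proved that
smooth solutions are unique among weak solutions fulfilling the energy
inequality, and we use his relative energy. {\sc Lebeau} \cite{Lebeau} and
{\sc Ibrahim, Majdoub, \& Masmoudi} \cite{IMM} proved loss of regularity and
ill-posedness. Nonuniqueness is known for wave maps \cite{Wid} and for very
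weak solutions of equations with derivative nonlinearities \cite{QZ}. We are
not aware of an earlier finite-energy example for \eqref{PDE}.

Several ideas are borrowed from elsewhere. Nonuniqueness through an instability
acting at all small scales is the scenario of {\sc Jia \& \v Sver\'ak}
\cite{JS} for the Navier--Stokes equations, for which cascade constructions
appear in \cite{CP,Hou}. Lack of selection by a vanishing regularization was
shown for passive scalars by {\sc Colombo, Crippa, \& Sorella} \cite{CCS}. That
nonnegative time-dependent potentials can amplify waves is due to
{\sc Colombini, Petkov, \& Rauch} \cite{CPR}. The production of a potential by
many small scatterers is classical, see {\sc Rauch \& Taylor} \cite{RT}.

\section{Locality}\label{locality}

In this section $d\ge1$, $p>2$, and the data belong to $H^1\cap L^p$. The
minimizer satisfies
\begin{equation}\label{var}
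\int_0^T\!\!\int\e^{-t/\epsi}\left(\epsi^2u^\epsi_{tt}\varphi_{tt}
+\nabla u^\epsi\cdot\nabla\varphi+f(u^\epsi)\varphi\right)=0
\end{equation}
whenever $I_\epsi(\varphi)<\infty$ and $\varphi(0)=\varphi_t(0)=0$. The first
lemma is an estimate of Agmon type.

\begin{lemma}[Finite speed]\label{speed}
Let $T=\infty$. Let $u^\epsi$ and $v^\epsi$ be minimizers whose data agree on
$\{|x|<R\}$. Then $u^\epsi-v^\epsi\to0$ in $L^2$ on compact subsets of
$\{t\ge0,\ |x|+3t<R\}$.
\end{lemma}

\begin{proof}
Put $w:=u^\epsi-v^\epsi$ and $\zeta(x):=(\e^{(R-|x|)/(6\epsi)}-1)^+$. All
double integrals are over $\{|x|<R,\ t>0\}$. Test both equations with
$\zeta^2w$ and subtract. Since $f$ is monotone and
$\nabla w\cdot\nabla(\zeta^2w)\ge-|\nabla\zeta|^2w^2$, we get
$$\epsi^2\iint\e^{-t/\epsi}\zeta^2w_{tt}^2
\le\frac1{36\epsi^2}\iint\e^{-t/\epsi}(\zeta+1)^2w^2.$$
If $y(0)=0$, integration by parts gives
$\int_0^\infty\e^{-t/\epsi}y^2\le4\epsi^2\int_0^\infty\e^{-t/\epsi}y_t^2$.
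Using this twice,
$$\iint\e^{-t/\epsi}\zeta^2w^2\le\frac89\iint\e^{-t/\epsi}(\zeta^2+1)w^2.$$
Hence $\iint\e^{-t/\epsi}\zeta^2w^2\le8\iint\e^{-t/\epsi}w^2$, which is bounded
by Theorem \ref{ST}. On the compact sets in question,
$\e^{-t/\epsi}\zeta^2\to\infty$ uniformly.
\end{proof}

The proof uses \eqref{var} only for $\varphi$ supported in $\{|x|\le R\}$. By
Fubini's theorem it also applies when $v^\epsi$ is a minimizer in a lower
dimension, extended constantly in the remaining variables.

\begin{lemma}[Independence of the horizon]\label{horizon}
Let $u^\epsi$ and $v^\epsi$ be the minimizers with the same data and horizons
$T<\infty$ and $\infty$. Then $u^\epsi-v^\epsi\to0$ in $C^1([0,T_0];L^2)$ for
all $T_0<T$.
\end{lemma}

\begin{proof}
The difference $w:=u^\epsi-v^\epsi$ is bounded in $H^1(0,T;L^2)$, by Theorem
\ref{ST} and the bound $\int_0^T\|u^\epsi_t\|_{L^2}^2\le C$ of
\cite[Lemma 1.3 and Subsect.\ 3.1]{St}. Take $T_1\in(T_0,T)$ and a smooth
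$\chi(t)\in[0,1]$ equal to $1$ on $[0,T_1]$ and to $0$ near and beyond $T$.
Test both equations with $\chi^4w$, subtract, and drop the two nonnegative
terms. Young's inequality gives
$$\int_0^T\!\!\int\e^{-t/\epsi}\chi^4w_{tt}^2
\le C\int_{T_1}^T\!\int\e^{-t/\epsi}(w_t^2+w^2)\le C\e^{-T_1/\epsi}.$$
Thus $\int_0^{T_0}\|w_{tt}\|_{L^2}^2\le C\e^{-(T_1-T_0)/\epsi}$, and
$w(0)=w_t(0)=0$.
\end{proof}

\section{Amplification}\label{ampl}

In Sections \ref{ampl} and \ref{cascade} we let $d=3$ and $p>6$. We write
$z=(x,t)$ and
$$\gamma:=\frac2{p-2}<\frac12,\qquad\alpha:=1-2\gamma,\qquad
\lz:=1+|z|,\qquad\omega(z):=\lz^{-1/2}.$$
Equation \eqref{PDE} is invariant under $u\mapsto\ell^{-\gamma}u(\cdot/\ell)$.
We shall choose a large $\mu\geq1$, then a small $\kappa$, and then a small $h$.
Constants denoted by $C$ depend only on $p$. Constants denoted by $K$ may depend
on $\mu$ and $\kappa$ as well, but not on $h$.

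\subsection{A formal argument}\label{formal}
Consider $\Box w+Ww=g_0$ with a source $g_0$ near the origin. Suppose that
$W\ge0$ is a small constant $\kappa$ on a region $M$ crossing the light cone of
the origin, and is large on a thin, later region $S$ inside that cone. By
Huygens' principle, the wave reaches $S$ only after scattering in $M$. To first
order in $\kappa$, its value on $S$ is the constant $-\frac\kappa{8\pi}\int g_0$.
If $\int_SW=8\pi\mu/\kappa$, the new source $-Ww$ has integral close to
$\mu\int g_0$, whereas a source with zero integral is not amplified.

It remains to realize $W$ as $f'(u)$. A solution focusing at scale $h$
contributes about $h^2$ to $\iint f'(u)$ and has squared $L^2$ norm about
$h^{3-2\gamma}$. A sum of $h^{-2}$ such solutions with random signs thus yields
a potential of order one, while its size away from the foci is about
$h^{\alpha/2}$. This is small exactly when $p>6$.

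\subsection{Light cones}
Let $\sigma_z$ be the measure on the double light cone with vertex $z=(x,t)$
which equals $dy/(4\pi|y-x|)$ on each nappe. A \emph{source} $g$ is an
integrable function on $\{t>0\}$, possibly plus a layer $g^1(x)\layer$ with
$g^1\in L^1$. Its total variation is denoted by $\|g\|$. The retarded solution
$\GG g$ of $\Box w=g$ is obtained by integrating $g$ over the past nappe, and a
layer prescribes the initial velocity. Hence $|\GG g(z)|\le\int|g|\,d\sigma_z$
for functions $g$, and Fubini's theorem gives
\begin{equation}\label{fub}
\|P\,\GG g\|\le\|g\|\sup_{z\in\operatorname{supp}g}\int|P|\,d\sigma_z.
\end{equation}
A ball of radius $r$ about $z'$ has $\sigma_z$-measure at most
$Cr^3/(r+|z-z'|)$. Summing over dyadic shells, we obtain
\begin{equation}\label{om}
\int\omega^5\,d\sigma_z\le C\omega(z).
\end{equation}

If $z-z'$ is future timelike for all $z'\in\operatorname{supp}g$ and $P$ is
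continuous, then
\begin{equation}\label{twice}
\GG(P\,\GG g)(z)=\frac1{8\pi}\int\Big(\int P\,d\nu_{z,z'}\Big)\,dg(z').
\end{equation}
Here $\nu_{z,z'}$ is a probability measure on the intersection of the past cone
of $z$ with the future cone of $z'$. For $z'=0$ and $z=(0,t)$, a direct
computation shows that it is the uniform measure on a sphere. In general it is
the image of such a measure under a Lorentz transformation and a translation.

Let $z_\pm:=(\pm e_1/2,1)$ and $M:=\{|x|\le1,\ 1/8\le t\le7/8\}$. The measure
$\nu_{z_\pm,0}$ is supported in $\{|x|=t,\ 1/4\le t\le3/4\}$. Each of the four
coordinates is an affine function on the sphere, so it is uniformly distributed
on an interval, and these intervals have length at least $1/2$. By continuity
we can fix an absolute constant $r_*\in(0,1/16)$ such that, for $|z'|\le r_*$
and $|z-z_\pm|\le2r_*$:
\begin{itemize}
\item $z-z'$ is future timelike and the support of $\nu_{z,z'}$ has distance at
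least $1/16$ from the complement of $M$;
\item under $\nu_{z,z'}$, each coordinate is uniformly distributed on an
interval of length at least $1/4$, and balls of radius $r$ have measure at most
$Cr^2$.
\end{itemize}
With $\tau:=\kappa^2/\mu\le r_*$, define
\begin{gather*}
Z:=\{t\ge0,\ |x|+t\le r_*\},\qquad D:=\{t\ge0,\ |x|+t\le2\},\\
S:=\bigcup_\pm\{|x\mp e_1/2|\le r_*,\ |t-1|\le\tau\},\qquad
W:=\kappa1_M+\frac{8\pi\mu}{\kappa|S|}1_S.
\end{gather*}
Note that $M\cup S\subset D$ and that $S$ is later than $M$. Slicing in time,
we find $\sigma_z(S)\le C\tau/\lz$ for all $z$ and $\sigma_z(S)\le C\tau^2$ for
$z\in S$. Therefore
\begin{equation}\label{W}
\int_MW\,d\sigma_z\le\frac{C\kappa}{\lz},\qquad
\int_SW\,d\sigma_z\le\frac{C\mu}{\kappa\lz},\qquad
\sup_{z\in S}\int_SW\,d\sigma_z\le C\kappa.
\end{equation}

\subsection{An approximate solution}

\begin{lemma}\label{pump}
For every $h$ small enough, depending on $p,\mu,\kappa$, there are $C^2$
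functions $U,B$ on $\{t\ge0\}$, odd in $x$, with
$\operatorname{supp}U\subset\{|x|\le t+3\}$,
$\operatorname{supp}B\subset M\cup S$, $U_t(\cdot,0)=0$, and
\begin{equation}\label{p1}
|U-B|\le h^{\alpha/16}\omega,\qquad|\Box U+f(B)|\le h^{\alpha/16}\omega^5,
\qquad\sup_t\|U(\cdot,t)\|_{C^3}\le h^{-7}.
\end{equation}
The potential $V:=f'(B)\ge0$ satisfies
\begin{gather}
\int_MV\,d\sigma_z\le C\kappa\,\omega(z),\quad
\int_SV\,d\sigma_z\le\frac{C\mu}\kappa\,\omega(z),\quad
\sup_{z\in S}\int_SV\,d\sigma_z\le C\kappa,\label{p2}\\
\sup_{z\in S,\,z'\in Z}\Big|\int V\,d\nu_{z,z'}-\kappa\Big|\le\kappa^2,\quad
\int_MV\le C\kappa,\quad\Big|\frac\kappa{8\pi}\int_SV-\mu\Big|\le\kappa.
\label{p3}
\end{gather}
\end{lemma}

\begin{proof}
\emph{Step 1: one focusing wave.} We use the weighted estimate of {\sc John}
\cite{John}. Let $\psi:=(1+|t|+r)^{-1}(1+||t|-r|)^{-1}$ with $r=|x|$. The radial
Duhamel formula, written in null coordinates, gives for $t\ge0$
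$$\GG(\psi^5)\le\frac Cr\int_{|t-r|}^{t+r}\frac{da}{(1+a)^2}\le C\psi.$$
Fix a smooth radial $\chi_0$ supported in the unit ball, with $\chi_0(0)=1$.
Since $p-1>5$, for small $\delta$ the contraction principle in the norm
$\sum_{|\beta|\le3}\sup|\partial_x^\beta\Phi|/\psi$ yields a global solution
$\Phi$ of \eqref{PDE} with data $(\delta\chi_0,0)$ and norm at most $C\delta$.
It is radial, even in $t$, and supported in $\{|x|\le|t|+1\}$. The equation
gives $|\Phi_{tt}|\le C\delta$, hence also $|\Phi_t|\le C\delta$.

Choose $\delta$ and $\rho$ by
$$\delta^{p-2}=h^{\alpha/4},\qquad\rho=h^{1/2+\alpha/4},$$
so that $h/(\delta\rho)\to0$. Let $\Phi_h:=h^{-\gamma}\Phi(\cdot/h)$. Let $\chi$
be a standard radial cutoff in $\Rz^4$, equal to $1$ for $|z|\le\delta\rho/2$
and to $0$ for $|z|\ge\delta\rho$. Put $q:=f'(\chi\Phi_h)$ and
$c_h:=\int_{\Rz^4}q$. Since $p-2>4$ and $\Phi\ge\delta/2$ on a fixed ball,
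\begin{equation}\label{q}
0\le q\le Ch^{\alpha/4-2}(1+|z|/h)^{2-p},\qquad
C^{-1}h^{2+\alpha/4}\le c_h\le Ch^{2+\alpha/4}.
\end{equation}

\emph{Step 2: a random sum.} Consider the cubes $Q$ of the grid
$\rho\mathbb Z^4$ that are contained in $(M\cup S)\cap\{x_1\ge0\}$. Let $Q'$ be
the concentric cube of side $(1-2\delta)\rho$. Choose, all independently, a
uniformly distributed point $z_Q\in Q'$ and a symmetric variable
$s_Q\in\{-1,0,1\}$ with
$$\mathbb P(s_Q\ne0)=W|_Q\,|Q'|/c_h\le Kh^{3\alpha/4}<1.$$
Extend the family $(Q,z_Q,s_Q)$ by the reflection $x\mapsto-x$, changing the
sign of $s_Q$, and then by $t\mapsto-t$, keeping the sign. There are at most
$Ch^{-3}$ cubes. Set
$$U:=\sum_Qs_Q\Phi_h(\cdot-z_Q),\qquad B:=\sum_Qs_Q(\chi\Phi_h)(\cdot-z_Q).$$
The symmetries, the supports, and the last bound in \eqref{p1} hold for every
outcome. The terms of $B$ are supported in their own cubes. Hence
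$V=\sum_Q|s_Q|\,q(\cdot-z_Q)$ and
\begin{align*}
R&:=U-B=\sum_Qs_Q\big((1-\chi)\Phi_h\big)(\cdot-z_Q),\\
R'&:=\Box U+f(B)=\sum_Qs_Q\big(f(\chi\Phi_h)-f(\Phi_h)\big)(\cdot-z_Q).
\end{align*}
Clearly $\Ez R=\Ez R'=0$. On $\{t\ge0\}$ we have $\Ez V\le W$, with equality at
the points of each $Q$ at distance at least $2\delta\rho$ from $\partial Q$.
The $2\delta\rho$-neighborhood of the grid hyperplanes has
$\nu_{z,z'}$-measure at most $C\delta$. Thus, as $h\to0$,
\begin{equation}\label{means}
\Ez\int V\,d\nu_{z,z'}\to\kappa\ \text{ uniformly on }S\times Z,\qquad
\Ez\int_SV\to\frac{8\pi\mu}\kappa.
\end{equation}

\emph{Step 3: concentration.} Consider the random variables
\begin{equation}\label{list}
\lz R(z),\qquad\lz^3R'(z),\qquad\int V\,d\pi,
\end{equation}
where $\pi$ is either $\nu_{z,z'}$ with $(z,z')\in S\times Z$, or the
restriction to $M$ or to $S$ of $\lz\sigma_z$ or of Lebesgue measure. Each of
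them splits into at most four sums $\sum\xi_Q$ of independent terms. We claim
that
\begin{equation}\label{bern}
|\xi_Q|\le Ch^{\alpha/4},\qquad\sum\Ez\xi_Q^2\le Kh^{\alpha/4}.
\end{equation}
Indeed, the terms of $R$ and $R'$ vanish unless $|z-z_Q|\ge\delta\rho/2$, and
then
$$\lz|\Phi_h(z-z_Q)|\le Ch^{1-\gamma}/\rho=Ch^{\alpha/4}.$$
In both cases it follows that $|\xi_Q|\le C\lz|\Phi_h(z-z_Q)|$. Using
$|\Phi|\le C\delta\psi$ and integrating first in time, we get
$$\sum\Ez\xi_Q^2\le\frac{K\lz^2}{c_h}\int_{|y|\le2}\Phi_h(z-y)^2\,dy
\le\frac{Kh^{3-2\gamma}}{c_h}\le Kh^{3\alpha/4}.$$
As for $\int V\,d\pi$, each $\pi$ gives mass at most $Cr^2$ to balls of radius
$r$. So $0\le\xi_Q\le Ch^{\alpha/4}$ by \eqref{q}, while
$\sum\Ez\xi_Q\le\int W\,d\pi\le K$. This proves \eqref{bern}.

By Bernstein's inequality, if $|\xi_Q|\le A$ and $\sum\Ez\xi_Q^2\le A^2$, then
$\sum\xi_Q$ deviates from its mean by more than $LA$, $L\ge1$, with probability
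at most $2\e^{-L/4}$. We take $A=Kh^{\alpha/8}$ and $L=h^{-\alpha/32}$. For
$|z|\le h^{-8}$, the variables \eqref{list} are Lipschitz functions of the
parameters $z,z'$ with constant at most $h^{-C}$, for every outcome. A union
bound over a net with polynomially many points in $1/h$ provides an outcome for
which all of them are within $h^{\alpha/12}$ of their means. By \eqref{W} and
\eqref{means}, this gives \eqref{p1}--\eqref{p3} for $|z|\le h^{-8}$. For
$|z|\ge h^{-8}$ we have $\omega(z)\le h^4$, and it suffices to observe that the
variables \eqref{list} are bounded by $h^{-3}$, again by \eqref{bern}.
\end{proof}

\subsection{The linear estimate}
We can now make the argument of Subsection \ref{formal} rigorous.

\begin{lemma}[Amplification]\label{lin}
Let $\kappa$ be small depending on $p,\mu$, and let $\vartheta$ be small
depending on $p,\mu,\kappa$. Let $M\cup S\subset A\subset D$, and let $P$ be a
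function on $A$ with $\sup_z\int_A|P|\,d\sigma_z\le\vartheta$. Suppose that
$g_0$ is a source supported in $Z$ and that $g,G\in L^1(A)$ satisfy
$$g=G-(V+P)\,\GG(g_0+g)\quad\text{in }A.$$
Then
$$\Big|\int g-\mu\int g_0\Big|\le\|g_0\|+K\|G\|,\qquad
\|g\|\le\mu\Big|\int g_0\Big|+\|g_0\|+K\|G\|.$$
\end{lemma}

\begin{proof}
With $w:=\GG(g_0+g)$, split $g$ into $g_M:=-V1_Mw$, $g_S:=-V1_Sw$, and
$g_E:=G-Pw$. We have $\GG g_S=0$ on $M$ by causality and $\GG g_0=0$ on $S$ by
Huygens' principle. So \eqref{fub} and \eqref{p2} give
\begin{align*}
\|g_M\|&\le C\kappa(\|g_0\|+\|g_M\|+\|g_E\|),\\
\|g_S\|&\le C\mu\kappa^{-1}(\|g_M\|+\|g_E\|)+C\kappa\|g_S\|,\\
\|g_E\|&\le\|G\|+\vartheta(\|g_0\|+\|g\|).
\end{align*}
Absorbing terms, we obtain $\|g_M\|\le C\kappa(\|g_0\|+\|g_E\|)$, then
$\|g_S\|\le C\mu\|g_0\|+K\|g_E\|$, and then
$\|g_E\|\le2\|G\|+K\vartheta\|g_0\|$. The same estimates now yield
\begin{align*}
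\|g_M+V1_M\GG g_0\|&\le C\kappa^2\|g_0\|+C\|g_E\|,\\
\|g_S-V1_S\,\GG(V1_M\GG g_0)\|&\le C\mu\kappa\|g_0\|+K\|g_E\|.
\end{align*}
By \eqref{twice} and \eqref{p3}, on $S$ the function $\GG(V1_M\GG g_0)$ differs
from $\frac\kappa{8\pi}\int g_0$ by at most $\kappa^2\|g_0\|$. Altogether,
$$\Big\|g-\frac\kappa{8\pi}V1_S\int g_0\Big\|
\le(C\mu\kappa+K\vartheta)\|g_0\|+K\|G\|.$$
The last bound in \eqref{p3} concludes the proof.
\end{proof}

\section{The cascade}\label{cascade}

\subsection{The data}
We may assume $k\ge2$. Let $\Lambda:=8/r_*$, and let $N\ge2$ be an integer
depending only on $p$, to be specified in Lemma \ref{ident}. Given an infinite
set $\JJ$ of positive integers, define
$$\ell_j:=\Lambda^{-L_j},\qquad L_0:=0,\qquad
L_{j+1}:=\begin{cases}NL_j&\text{if }j\in\JJ,\\L_j+1&\text{otherwise.}\end{cases}$$
We choose $\JJ$ so sparse that $L_J\le2J$ for all $J\in\JJ$. Then $L_j\le2Nj$
for all $j$. Set
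$$\Gamma:=\Lambda^{2N(k+4)},\qquad\mu:=3\Gamma,\qquad\eta:=h^{\alpha/16},
\qquad b_j:=\eta\Gamma^{-j}\le\eta\ell_j^{k+4}.$$
Apply Lemma \ref{pump} with $h_j:=h\ell_j^{\alpha/28}$ in place of $h$, and
rescale the resulting functions:
$$U_j:=\ell_j^{-\gamma}U(\cdot/\ell_j),\quad
B_j:=\ell_j^{-\gamma}B(\cdot/\ell_j),\quad V_j:=f'(B_j),\quad
\omega_j:=\omega(\cdot/\ell_j).$$
Let $M_j,S_j,Z_j,D_j$ be the dilates of $M,S,Z,D$ by $\ell_j$, and let
$A_j:=D_j\setminus D_{j+1}$. Then $M_j\cup S_j\subset A_j$ and
$D_{j+1}\subset Z_j$.

The function $U_j(\cdot,0)$ is supported in $\{|x|\le3\ell_j\}$, and \eqref{p1}
gives
\begin{equation}\label{data}
\|\nabla U_j(\cdot,0)\|_{L^2}^2\le Ch^{-14}\ell_j^{\alpha/2},\qquad
\|U_j(\cdot,0)\|_{L^p}^p\le C\ell_j^\alpha.
\end{equation}
Hence the odd, compactly supported function
$$u^0:=\sum_{j\ge0}U_j(\cdot,0)$$
belongs to $H^1\cap L^p$. As $|U_j(\cdot,0)|\le\ell_j^{\alpha^2/448-\gamma}$,
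it is continuous if $p\ge1000$.

Fix an even function $0\le\phi\in C_0^\infty(\{r_*/2<|x|<r_*\})$ with
$\int\phi=1$, and put $\phi_j:=\ell_j^{-3}\phi(\cdot/\ell_j)$. The layer
$\phi_j\layer$ is supported in $Z_j\setminus D_{j+1}$. Let
$$\Theta:=\prod_{j\ge0}\Big[-\frac{b_{j+1}}2,\frac{b_{j+1}}2\Big],\qquad
u^1_\theta:=\sum_{j\ge0}\theta_j\phi_j\quad\text{for }\theta\in\Theta.$$
With the product topology, $\Theta$ is compact and metrizable, and
$\theta\mapsto u^1_\theta$ is continuous into $C^k$. To a function $u$ with
initial velocity $u^1_\theta$ we associate the numbers
$$X_j(u):=\sum_{l\ge j}\theta_l-\int_{D_j}f(u).$$

\subsection{Uniform estimate for truncated data}
Let $J\in\JJ$ and $n\le J$, and let $\theta\in\Theta$ with $\theta_j=0$ for
$j>n$. With all sums taken over $0\le j\le J$, define
\begin{gather*}
\sU:=\sum U_j,\qquad\sB:=\sum B_j,\qquad\sV:=\sum V_j=f'(\sB),\\
\Omega:=\sum\ell_j^{-\gamma}\omega_j,\qquad
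H:=\sum\ell_j^{-\gamma}(V_j+\ell_j^{-2}\omega_j^5).
\end{gather*}
Let $v=v^J_\theta$ be the solution of \eqref{PDE} with data
$(\sU(\cdot,0),u^1_\theta)\in H^3\times H^2$. By the standard local theory, it
exists in this class as long as it remains bounded. The constants below do not
depend on $J$, $n$, or $\theta$.

The term $\ell_j^{-\gamma}\omega_j$ is comparable to
$\min\{\ell_j^{-\gamma},\ell_j^{1/2-\gamma}|z|^{-1/2}\}$. Since $0<\gamma<1/2$,
\begin{equation}\label{Om}
\Omega\le C\max_{j\le J}\ell_j^{-\gamma}\omega_j\le C(\ell_J+|z|)^{-\gamma}.
\end{equation}
In particular, $\Omega\le C\ell_j^{-\gamma}$ on $M_j\cup S_j$. Together with
\eqref{om}, \eqref{p2}, \eqref{p3}, and
$\sum\ell_j^{-2-\gamma}\omega_j^5\le C|z|^{-2-\gamma}$, this gives
\begin{equation}\label{H}
\Omega(\sV+\Omega^{p-2})\le CH,\qquad\GG H\le K\Omega,\qquad
\int_{D_j}H\le K\ell_j^{2-\gamma}.
\end{equation}
Moreover, $|\sU-\sB|\le\eta\Omega$, and Young's inequality shows that
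\begin{equation}\label{pot}
|f'(\sU+w)-\sV|\le C\sqrt\eta\,(\sV+\Omega^{p-2})
\quad\text{if }|w|\le\sqrt\eta\,\Omega.
\end{equation}
The integral of $\ell_l^{-2}\omega_l^{p-2}$ over $A_j$ with respect to any
$\sigma_z$ is at most $C(\ell_j/\ell_l)^2$ for $l\le j$, and at most
$C(\ell_l/\ell_{j+1})^{(p-6)/2}$ for $l>j$. As $\sV=V_j$ on $A_j$, we get
\begin{equation}\label{kato}
\sup_z\int_{A_j}(\sV+\Omega^{p-2})\,d\sigma_z\le K\qquad(j\le J).
\end{equation}
The statement of Lemma \ref{lin} is invariant under scaling. For small $h$ it
therefore applies on each $A_j$, $j\le J$, to every potential that differs from
$\sV$ by at most the right-hand side of \eqref{pot}.

For $0\le i\le J$, consider the property
\begin{equation}\tag*{$(*)_i$}
v\text{ exists on }[0,2\ell_i]\text{ and }
|v-\sU|\le\tfrac12\sqrt\eta\,\Omega\text{ there.}
\end{equation}

\begin{lemma}[Uniform estimate]\label{unif}
Property $(*)_J$ holds. If $i<J$, $(*)_{i+1}$ holds, and $|X_j(v)|\le b_j$ for
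$i<j\le J$, then $(*)_i$ holds.
\end{lemma}

\begin{proof}
We treat both claims together, the first being the case $i=J$. Let $w:=v-\sU$
and suppose that $|w|\le\sqrt\eta\,\Omega$ up to some time $t_*\le2\ell_i$. We
show that $|w|\le K\eta\Omega$ up to that time. For small $h$, the lemma then
follows by continuity. All functions are considered for $t\le t_*$, where
$V_j=0$ for $j<i$.

We have $\Box w+\sV w=\mathcal R$, where
$$-\mathcal R=\big[f(v)-f(\sB)-\sV(v-\sB)\big]+\sV(\sU-\sB)
+\sum\big(\Box U_j+f(B_j)\big).$$
The bracket is at most $C\eta\Omega(\sV+\Omega^{p-2})$ in modulus. So
$|\mathcal R|\le C\eta H$ by \eqref{p1} and \eqref{H}. Since
$|\GG(\phi_j\layer)|\le C\ell_j^{-2}\omega_j$, it follows that
$$w=w_0+\sum\GG g_j,\qquad g_j:=-V_jw,\qquad|w_0|\le K\eta\Omega.$$
Let $a_j$ and $a_j'$ be the suprema of $\ell_j^\gamma|w|$ over $M_j$ and $S_j$
(zero if the set does not meet $\{t\le t_*\}$). Put
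$r:=\max_j(\kappa a_j+\mu a_j'/\kappa)$. By \eqref{p2} and \eqref{p3},
$|\GG g_j|\le Cr\ell_j^{-\gamma}\omega_j$ and $\|g_j\|\le Cr\ell_j^{2-\gamma}$.
Hence
\begin{equation}\label{r}
|w|\le(K\eta+Cr)\Omega,\qquad a_j\le K\eta+Cr.
\end{equation}

Suppose that $S_j$ meets $\{t\le t_*\}$, and let $g:=\sum_{l>j}g_l$. This
source is supported in $D_{j+1}$, and $\|g\|\le Cr\ell_j^{2-\gamma}$. It
vanishes if $j=J$. Otherwise, we integrate
$g=-f(v)-\Box\sU-\mathcal R$ over $D_{j+1}$. As $\Box\sU$ is odd,
$$\Big|\int g\Big|=\Big|X_{j+1}(v)-\sum_{l>j}\theta_l
-\int_{D_{j+1}}\mathcal R\Big|\le K\eta\ell_j^{2-\gamma}.$$
By causality and Huygens' principle,
\begin{align*}
w&=w_0+\GG g-\GG(V_j1_{M_j}w)&&\text{on }M_j,\\
w&=w_0-\GG(V_j1_{M_j}w)-\GG(V_j1_{S_j}w)&&\text{on }S_j.
\end{align*}
Insert the first identity into the second. By \eqref{twice}, \eqref{p2}, and
\eqref{p3},
$$a_j'\le K\eta+C\kappa^2r+C\kappa^2a_j+C\kappa a_j'.$$
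With \eqref{r}, this gives $a_j'\le K\eta+C\kappa^2r$ and then
$r\le K\eta+C\mu\kappa r$. For small $\kappa$ we conclude that $r\le K\eta$,
and \eqref{r} yields the claim.
\end{proof}

\subsection{Steering}
The next lemma is a shooting argument of Wa\.zewski type.

\begin{lemma}[Steering]\label{steer}
Let $0\le i\le n\le J\in\JJ$ and $|c|\le b_i$. Let $\theta\in\Theta$ with
$\theta_j=0$ for $j>n$. One can change the single entry $\theta_n$, remaining
in $\Theta$, so that $(*)_i$ holds and $X_i(v)=c$.
\end{lemma}

\begin{proof}
By uniqueness and finite speed of propagation, $v$ is odd in $D_{n+1}$ as long
as it exists. So $X_j(v)=0$ for $j>n$, and Lemma \ref{unif} gives $(*)_n$ for
every admissible $\theta_n$.

Assume $(*)_j$ for some $j\le n$. The even part
$\bar v(x,t):=\frac12(v(x,t)+v(-x,t))$ satisfies $\bar v=\GG g$, where
$$g:=u^1_\theta\layer-\widetilde V\bar v,\qquad
\widetilde V(x,t):=\int_0^1f'\big(sv(x,t)-(1-s)v(-x,t)\big)\,ds.$$
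Since $\sU$ is odd and $\Omega$ is even, $\widetilde V$ obeys the bound
\eqref{pot}. Since $\widetilde V\bar v$ is the even part of $f(v)$, the
integral of $g$ over $D_j$ is $X_j:=X_j(v)$. Let $Y_j$ be the total variation
of $g$ on $D_j$, and put
$$x_j:=X_{j+1}+\theta_j,\qquad y_j:=Y_{j+1}+|\theta_j|.$$
We apply Lemma \ref{lin} on $A_j$ with $G=0$ and
$g_0=g|_{D_{j+1}}+\theta_j\phi_j\layer$, and obtain
\begin{equation}\label{rec}
|X_j-\mu x_j|\le2y_j,\qquad Y_j\le\mu|x_j|+2y_j\le|X_j|+4y_j.
\end{equation}

We now construct nested compact intervals
$\mathcal I_{n+1}\supset\dots\supset\mathcal I_i$ of values of $\theta_n$,
starting from the whole admissible interval. Suppose that, on
$\mathcal I_{j+1}$,
\begin{itemize}
\item $(*)_j$ holds, $|X_l|\le b_l$ for $l>j$, and $Y_{j+1}\le2b_{j+1}$;
\item $x_j$ takes a value $\ge b_{j+1}/2$ and a value $\le-b_{j+1}/2$.
\end{itemize}
This is true for $j=n$, where $Y_{n+1}=0$ and $x_n=\theta_n$. We have
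$y_j\le3b_{j+1}$, $\mu=3\Gamma$, and $\Gamma\ge12$. By \eqref{rec}, the
continuous function $\theta_n\mapsto X_j$ takes a value $\ge b_j$ and a value
$\le-b_j$. Let $\mathcal I_j$ be a compact subinterval which it maps onto
$[-b_j,b_j]$. On $\mathcal I_j$ we have $Y_j\le b_j+12b_{j+1}\le2b_j$. If
$j>i$, Lemma \ref{unif} and $|\theta_{j-1}|\le b_j/2$ show that both
assumptions hold with $j-1$ in place of $j$. Finally, $X_i$ takes the value $c$
on $\mathcal I_i$.
\end{proof}

\subsection{Passage to the limit as $J\to\infty$}
Supercritical weak solutions are controlled only by their energy. The large
gaps $\ell_{J+1}=\ell_J^N$ allow us to identify them nevertheless.

\begin{lemma}[Identification]\label{ident}
Let $i\le n$, and let $\theta\in\Theta$ with $\theta_j=0$ for $j>n$. Suppose
that, along a sequence $J\to\infty$ in $\JJ$, the solution $v^J_\theta$ exists
on $[0,2\ell_i]$ and satisfies $|v^J_\theta-\sU|\le\sqrt\eta\,\Omega$ there. If
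$u$ is any De Giorgi limit with data $(u^0,u^1_\theta)$, then $v^J_\theta\to u$
in $L^p(\Rz^3\times(0,2\ell_i))$.
\end{lemma}

\begin{proof}
Write $v=v_\theta^J$ and $w:=u-v$. The data are odd on $\{|x|<r_*\ell_n/2\}$.
Comparing $u^\epsi$ with $-u^\epsi(-x,t)$ in Lemma \ref{speed}, we find
$n'>n$, independent of $J$, such that $u$ is odd in $D_{n'}$. So is $v$. We
take $J\ge n'$. Comparing $u^\epsi$ with $0$ on balls outside the support of
the data, we also see that $w$ is supported in a fixed ball for $t\le2$.

In this proof, $A\lesssim B$ means $A\le C_*\ell_J^{-a}B$, where $C_*$ is
independent of $J$ and \emph{the exponent $a$ depends only on $p$}. By
\eqref{p1} and \eqref{Om}, $\|v\|_{L^\infty}\lesssim1$, and the data of $v$
have norm $\lesssim1$ in $H^3\times H^2$. Apply the linear energy estimate to
$\Box v=-f(v)$, using
$\|f(v)\|_{H^s}\le C\|v\|_{L^\infty}^{p-2}\|v\|_{H^s}$ successively for
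$s=0,1,2$. This gives $\|v_t\|_{L^\infty}\le C\sup_t\|v_t\|_{H^2}\lesssim1$.

\emph{Step 1: relative energy.} Following \cite{Struwe}, let
\begin{gather*}
\EE(t):=\int\Big(\tfrac12w_t^2+\tfrac12|\nabla w|^2+\tfrac12|u|^p
-\tfrac12|v|^p-f(v)w\Big)dx,\\
\NN:=f(u)-f(v)-f'(v)w.
\end{gather*}
Then $\|\nabla w\|_{L^2}^2+\|w\|_{L^p}^p\le C\EE$ and
$|\NN|\lesssim w^2+|w|^{p-1}$. We have
$$E(u,u_t)-E(v,v_t)=\EE+\int\big(v_tw_t+\nabla v\cdot\nabla w+f(v)w\big)dx.$$
Testing the equation for $w$ with $v_t$ shows that the last integral has
derivative $-\int\NN v_t$. By the energy inequality for $u$ and energy
conservation for $v$,
$$\EE(t)\le\mathcal M(t):=\EE(0)+\int_0^t\!\!\int|\NN v_t|
\quad\text{for a.e. }t.$$
Put $\xi:=\ell_{J+1}^{\alpha/4}=\ell_J^{N\alpha/4}$. Since
$w(0)=\sum_{j>J}U_j(\cdot,0)$ and $w_t(0)=0$, \eqref{data} gives
$\EE(0)\lesssim\xi^2$. Suppose that $\mathcal M(t_*)\le\xi$ for some
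$t_*\le2\ell_i$.

\emph{Step 2: an $L^1$ bound.} Let $w_f$ be the free wave with data
$(w(0),0)$. It is odd, and $\|w_f(t)\|_{L^1}\le C\|w(0)\|_{L^2}\lesssim\xi$.
Set $G:=-(\NN+f'(v)w_f)1_{\{t<t_*\}}$. By Poincar\'e's inequality,
$\|G\|\lesssim\xi$. The Volterra equation $g=G-f'(v)\GG g$ has a unique
integrable solution for $t\le2\ell_i$, and $w=w_f+\GG g$ for $t\le t_*$. In
$D_{n'}$ the function $G$ is odd and $f'(v)$ is even, so $g$ is odd there.

On $D_{J+1}$ we have $f'(v)\le C\sqrt\eta\,\ell_J^{-2}$ by \eqref{Om} and
\eqref{pot}. Hence \eqref{fub} gives $\|g\|_{L^1(D_{J+1})}\le2\|G\|$. For
$n'\le j\le J$ we apply Lemma \ref{lin} on $A_j$ with $g_0=g|_{D_{j+1}}$. As
$\int g_0=0$, the factor $\mu$ does not appear:
$$\|g\|_{L^1(D_j)}\le2\|g\|_{L^1(D_{j+1})}+K\|G\|.$$
Since $2^J\le\ell_J^{-1}$, we obtain
$\|g\|_{L^1(D_{n'})}\le K2^J\|G\|\lesssim\xi$. Outside $D_{n'}$, the function
$|v|\le|\sB|+2\sqrt\eta\,\Omega$ is bounded independently of $J$. Gronwall's
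lemma and the inequality $\|\GG g(t)\|_{L^1}\le t\|g\|_{L^1(\Rz^3\times(0,t))}$
now give $\|g\|\lesssim\xi$. Thus $\|w(t)\|_{L^1}\lesssim\xi$ for $t\le t_*$.

\emph{Step 3: conclusion.} Each $r\in\{2,p-1\}$ lies strictly between $1$ and
$p$. We can therefore write $r=\lambda_1+6\lambda_2+p\lambda_3$, with positive
$\lambda_1,\lambda_2,\lambda_3$ of sum one depending only on $p$. By the
H\"older and Sobolev inequalities, for a.e.\ $t\le t_*$,
$$\int|w|^r\le\Big(\int|w|\Big)^{\lambda_1}\Big(\int w^6\Big)^{\lambda_2}
\Big(\int|w|^p\Big)^{\lambda_3}\lesssim\xi^{1+2\lambda_2}.$$
Hence both $\mathcal M(0)$ and $\mathcal M(t_*)$ are at most
$C_*\ell_J^{-a}\xi^{1+\lambda}$, where $a,\lambda>0$ depend only on $p$. We fix
$N>4a/(\alpha\lambda)$. For large $J$ this bound is less than $\xi/2$. As
$\mathcal M$ is continuous, $\mathcal M\le\xi$ on all of $[0,2\ell_i]$, and
$\xi\to0$.
\end{proof}

\section{Proof of the theorems}\label{proofs}

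\begin{proof}[Proof of Theorem \ref{main}]
Let first $d=3$ and $T=\infty$. Denote by $u^\epsi_\theta$ the minimizer with
data $(u^0,u^1_\theta)$.

\emph{Step 1: density.} We claim that, for all $i\ge0$ and $|c|\le b_i$, the
set of $\theta$ with $\lim_{\epsi\to0}X_i(u^\epsi_\theta)=c$ is dense in
$\Theta$. Fix $n\ge i$ and admissible $\theta_0,\dots,\theta_{n-1}$, and set
$\theta_j=0$ for $j>n$. It suffices to find a suitable $\theta_n$.

For each $J\in\JJ$ with $J\ge n$, Lemma \ref{steer} provides a value
$\theta_n^J$ and a solution $\tilde v^J$ fulfilling $(*)_i$ and
$X_i(\tilde v^J)=c$. Let $\theta_n$ be the limit of $\theta_n^J$ along a
subsequence. The solutions $\tilde v^J$ and $v^J_\theta$ coincide in $D_{n+1}$,
and outside $D_{n+1}$ the former is bounded independently of $J$. We use
Gronwall's lemma together with
$\|\GG g(t)\|_{L^\infty}\le\int_0^t(t-s)\|g(s)\|_{L^\infty}ds$. It shows that,
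for large $J$, the solution $v^J_\theta$ exists on $[0,2\ell_i]$ and
$$|v^J_\theta-\tilde v^J|\le C_*|\theta_n-\theta_n^J|,$$
with $C_*$ independent of $J$. Thus $X_i(v^J_\theta)\to c$. Since
$\Omega\ge\omega$ is bounded from below on the supports, Lemma \ref{ident}
applies. It gives $X_i(u)=c$ for every De Giorgi limit $u$. By Theorem
\ref{ST} with $q=p-1$, we conclude that $X_i(u^\epsi_\theta)\to c$.

\emph{Step 2: continuity.} For fixed $\epsi$, the map
$\theta\mapsto X_i(u^\epsi_\theta)$ is continuous. Indeed, let
$\theta'\to\theta$. Adding $t(u^1_\theta-u^1_{\theta'})$ maps one class of
competitors onto the other, and $I_\epsi$ of this correction tends to zero.
Hence the minima converge, and
$u^\epsi_{\theta'}+t(u^1_\theta-u^1_{\theta'})$ is a minimizing sequence for
the data $(u^0,u^1_\theta)$. By Clarkson's inequality it converges to
$u^\epsi_\theta$ in $L^p(\e^{-t/\epsi}dx\,dt)$.

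\emph{Step 3: Baire's theorem.} For $i\ge0$, $m\ge1$, and rational
$c\in[-b_i,b_i]$, the set
$$\big\{\theta\in\Theta\ :\ |X_i(u^\epsi_\theta)-c|<1/m
\text{ for some }\epsi<1/m\big\}$$
is open and dense. Choose $\theta$ in the intersection of these sets and let
$u^1:=u^1_\theta$. For every $i$, each point of $[-b_i,b_i]$ is a cluster value
of $X_i(u^\epsi)$ as $\epsi\to0$. By Theorem \ref{ST}, it equals $X_i(u)$ for
some De Giorgi limit $u$. These limits have pairwise different restrictions to
$D_i$, and the sets $D_i$ shrink to the origin.

\emph{Step 4: general $d$ and $T$.} For $d>3$, write
$x=(x',x'')\in\Rz^3\times\Rz^{d-3}$. Multiply $u^0(x')$ and $u^1(x')$ by a
smooth compactly supported function of $x''$ equal to $1$ for $|x''|\le10$. By
Lemma \ref{speed} and the remark following it, the $d$-dimensional and the
three-dimensional minimizers have the same limits, along the same sequences, on
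$\{|x|+3t<10\}$. This set contains $D_i\times\{|x''|\le\ell_i\}$ for all $i$.
Finally, by Lemma \ref{horizon}, the limits on $\{t<T\}$ are the same for the
horizons $T$ and $\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nonuniq}]
Fix $|c|\le b_0$. For $J\in\JJ$, apply Lemma \ref{steer} with $i=0$, $n=J$, and
$\theta_j=0$ for $j\ne J$. We obtain solutions $v^J$ on $[0,2]$ with
$X_0(v^J)=c$, whose data converge to $(u^0,0)$ in $(H^1\cap L^p)\times L^2$.
They conserve the energy and are supported in a fixed ball. By $(*)_0$ and
\eqref{Om}, they are uniformly bounded for $t\ge t_0>0$.

A subsequence converges in $L^{p-1}$ to a solution $u$ with data $(u^0,0)$. This
solution is weakly continuous in the energy space, is bounded for
$t\ge t_0>0$, and satisfies $E(u(t),u_t(t))\le E(u^0,0)$ and
$-\int_{D_0}f(u)=c$. In particular, different values of $c$ give different
solutions. As $f(u)\in L^\infty(t_0,2;L^2)$, the linear theory shows that on
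$(0,2]$ the solution is strongly continuous and its energy is constant. By weak
lower semicontinuity as $t\to0$, this constant is at least $E(u^0,0)$, and
hence equal to it. Each of the three terms of the energy then converges as
$t\to0$, and uniform convexity gives strong continuity at $t=0$.
\end{proof}

\subsection{Comments and extensions}\label{comments}

Lemma \ref{horizon} holds for all $d\geq1$ and $p>2$. It shows that the
finite-horizon limits of \cite{St} are exactly the restrictions of De Giorgi
limits. In particular, they attain the initial velocity $u^1$, a point left
open in \cite{St}, and they satisfy the energy inequality.

For $d=3$, the proof shows that nonconvergence is Baire generic in the family
$\{u^1_\theta\}_{\theta\in\Theta}$. Taking $h$ small makes all these velocities
arbitrarily small in $C^k$. The datum $u^0$ is $C^3$ away from a single point.

Two questions remain undecided. The first concerns finite-energy data with
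$2d/(d-2)\le p\le6$. For $d=3$ this is only the endpoint $p=6$, but for
$d\ge4$ it includes supercritical exponents. Our construction needs $p>6$, as
explained in Subsection \ref{formal}.

The second is Conjecture \ref{conj} for $C_0^\infty$ data. By Theorem \ref{ST}
and the uniqueness theorem of \cite{Struwe}, the whole family $u^\epsi$
converges as long as the smooth solution exists. A smooth counterexample must
therefore blow up first. Real-valued blow-up has recently been obtained for
certain pairs $(d,p)$ with $d\ge4$ by {\sc Cadiot, Ionescu, \& Palasek}
\cite{CIP} and by {\sc Shao, Wei, \& Zhang} \cite{SWZ}, and to our knowledge it
is open for $d=3$. Theorem \ref{main} shows that, for $d\geq 3$ and $p>6$, any
proof of full convergence has to use more about the data than their belonging
to $H^1\cap L^p$.

\begin{thebibliography}{99}

\bibitem{ABMS} G. Akagi, V. B\"ogelein, A. Marveggio, and U. Stefanelli,
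Weighted Inertia-Dissipation-Energy approach to doubly nonlinear wave
equations, arXiv:2401.08856.

\bibitem{CIP} M. Cadiot, A. D. Ionescu, and S. Palasek, Finite-time blow-up for
the real-valued defocusing energy-supercritical NLW, arXiv:2610.06678.

\bibitem{CP} M. P. Coiculescu and S. Palasek, Non-uniqueness of smooth
solutions of the Navier--Stokes equations from critical data, arXiv:2503.14699.

\bibitem{CPR} F. Colombini, V. Petkov, and J. Rauch, Exponential growth for the
wave equation with compact time-periodic positive potential, \emph{Comm. Pure
Appl. Math.} 62 (2009).

\bibitem{CCS} M. Colombo, G. Crippa, and M. Sorella, Anomalous dissipation and
lack of selection in the Obukhov--Corrsin theory of scalar turbulence,
\emph{Ann. PDE} 9 (2023).

\bibitem{DG} E. De Giorgi, Conjectures concerning some evolution problems,
\emph{Duke Math. J.} 81 (1996), 255--268.

\bibitem{GV} J. Ginibre and G. Velo, The global Cauchy problem for the non
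linear Klein--Gordon equation, \emph{Math. Z.} 189 (1985), 487--505.

\bibitem{Hou} T. Y. Hou, X. Qin, P. Song, and W. Zhang, A viscous cascade
construction of nonunique Leray--Hopf solutions to the unforced 3D
Navier--Stokes equations, arXiv:2611.06117.

\bibitem{IMM} S. Ibrahim, M. Majdoub, and N. Masmoudi, Well- and ill-posedness
issues for energy supercritical waves, \emph{Anal. PDE} 4 (2011).

\bibitem{JS} H. Jia and V. \v Sver\'ak, Are the incompressible 3d
Navier--Stokes equations locally ill-posed in the natural energy space?,
\emph{J. Funct. Anal.} 268 (2015).

\bibitem{John} F. John, Blow-up of solutions of nonlinear wave equations in
three space dimensions, \emph{Manuscripta Math.} 28 (1979), 235--268.

\bibitem{Lebeau} G. Lebeau, Perte de r\'egularit\'e pour les \'equations
d'ondes sur-critiques, \emph{Bull. Soc. Math. France} 133 (2005).

\bibitem{MP} E. Mainini and D. Percivale, On the weighted inertia-energy
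approach to forced wave equations, arXiv:2305.00731.

\bibitem{QZ} P. Qu and M. Zhang, Sharp non-uniqueness of weak solutions to the
semilinear wave equation, arXiv:2609.15442.

\bibitem{RT} J. Rauch and M. Taylor, Potential and scattering theory on wildly
perturbed domains, \emph{J. Funct. Anal.} 18 (1975), 27--59.

\bibitem{ST} E. Serra and P. Tilli, Nonlinear wave equations as limits of
convex minimization problems: proof of a conjecture by De Giorgi, \emph{Ann. of
Math.} 175 (2012), 1551--1574.

\bibitem{ST2} E. Serra and P. Tilli, A minimization approach to hyperbolic
Cauchy problems, \emph{J. Eur. Math. Soc.} 18 (2016).

\bibitem{SWZ} F. Shao, D. Wei, and Z. Zhang, On blow-up for the supercritical
defocusing nonlinear scalar wave equation, arXiv:2610.19757.

\bibitem{St} U. Stefanelli, The De Giorgi conjecture on elliptic
regularization, \emph{Math. Models Methods Appl. Sci.} 21 (2011), 1377--1394;
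arXiv:1010.3543.

\bibitem{Survey} U. Stefanelli, The Weighted Inertia-Energy-Dissipation
Principle, arXiv:2407.20933.

\bibitem{Struwe} M. Struwe, On uniqueness and stability for supercritical
nonlinear wave and Schr\"odinger equations, \emph{Int. Math. Res. Not.} (2006),
Art. ID 76737.

\bibitem{Te} L. Tentarelli, On the extensions of the De Giorgi approach to
nonlinear hyperbolic equations, arXiv:1804.02034.

\bibitem{TT} L. Tentarelli and P. Tilli, De Giorgi's approach to hyperbolic
Cauchy problems: the case of nonhomogeneous equations, arXiv:1709.09111.

\bibitem{Wid} K. Widmayer, Non-uniqueness of weak solutions to the wave map
problem, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 32 (2015),
519--532.

\end{thebibliography}

\end{document}
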